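\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\bx}{\mathbf x}
\newcommand{\bz}{\mathbf z}
\newcommand{\bV}{\mathbf V}
\newcommand{\fb}{\mathfrak b}
\newcommand{\one}{\mathbf 1}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
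\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Non-uniqueness of Plane Steady Navier--Stokes Flows\\ Past an Obstacle Made of Small Disks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider the steady flow of a viscous incompressible fluid past a fixed obstacle in the plane, with the no-slip condition, a constant velocity at infinity and no external force. The flow is known to be unique at small Reynolds numbers. We prove that uniqueness fails in general. For every $N$ and every sufficiently large Reynolds number, we construct a finite union of disjoint disks past which there are at least $2^N$ smooth steady flows with finite Dirichlet integral. The disks form a cloud with a prescribed nonconstant density $\rho$, which acts as a drag term $\rho u$. We solve the effective equation in streamline coordinates, with constants independent of the viscosity. We then choose $\rho$ to consist of pairs of weak, finely striped screens, each pair having two steady states. A fixed point argument gives exact flows past the disks for all combinations of these states.
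\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and statement of the results}

\subsection{The exterior problem and related works}
A rigid obstacle is held at rest in a viscous fluid which moves with a constant velocity far away. The question we address is whether the obstacle, the viscosity and this velocity determine the steady flow. The mathematical study of the problem goes back to Leray \cite{Leray}. In the plane, Finn and Smith \cite{FS} constructed a solution at small Reynolds numbers. Korobkov and Ren \cite{KR} proved, also at small Reynolds numbers, that it is the only solution with finite Dirichlet integral. We refer to \cite[Chapter XII]{Galdi} for the general theory.

At large Reynolds numbers, uniqueness has long been expected to fail. Bifurcation theorems for exterior flows, such as that of Galdi and Rabier \cite{GR}, give sufficient conditions for this. These conditions concern the linearization at a flow which is not known explicitly. The classical rigorous examples of non-uniqueness use other driving mechanisms: a flux through the boundary \cite{Hamel}, a moving wall \cite{Velte}, or a body force \cite{Yudovich}. For an obstacle at rest in a uniform stream, with no force, we know of no earlier example. The purpose of this paper is to give one.

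Our starting point is the work of Anjana E.~J. and Sini \cite{AS} on the Calder\'on problem. They use a cloud of small resonant droplets, with a prescribed nonconstant density, to insert a zeroth-order coefficient of their choice into an acoustic equation. They compare the cloud with the effective medium by spreading each droplet over a ball of the size of a cell, and they control the comparison by coercivity. We take from \cite{AS} the idea of treating this coefficient as a design parameter, and we follow the same scheme of comparison. Here the inclusions are rigid disks, and their strength is tuned by the radius instead of a resonance. That such disks produce a drag term is classical; see Brinkman \cite{Brinkman} and Allaire \cite{Allaire}, and Cioranescu and Murat \cite{CM} for the scalar case.

We also use the streamline coordinates of von Mises \cite{Mises}, and Fourier norms of the type introduced in \cite{DR,LL}. The linear response of a stream to a screen was studied by Taylor and Batchelor \cite{TB}. Large-scale instabilities caused by the Reynolds stress of a fine-scale flow appear in \cite{FSS}.

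\subsection{The flow model}
We write $\bx=(x,y)$, $e_1=(1,0)$ and $\nabla^\perp=(\partial_y,-\partial_x)$, and $B_R$ is the open disk of radius $R$ about the origin. An \emph{obstacle} is a finite union $D$ of pairwise disjoint closed disks. For a viscosity $\nu>0$, the problem is
\begin{equation}\label{eq:NS}
 \begin{cases}
 -\nu\Delta u+u\cdot\nabla u+\nabla p=0,\quad \dv u=0&\text{in }\R^2\setminus D,\\
 u=0&\text{on }\partial D,\\
 u(\bx)\to e_1&\text{uniformly as }|\bx|\to\infty.
 \end{cases}
\end{equation}
A \emph{solution} is a velocity field $u$ which is smooth up to $\partial D$, satisfies \eqref{eq:NS} for some $p$, and has $\nabla u\in L^2(\R^2\setminus D)$. The words even and odd refer to the second variable. A vector field is \emph{symmetric} if its first component is even and its second component is odd.

\begin{assumption}[The cloud of disks]\label{ass:cloud}
Let $\rho\in C^1_c(B_R)$ be even and nonnegative. For $d>0$, consider the squares $Q$ of the grid $d\mathbb Z^2$ whose centers $\bx_Q$ satisfy $\rho(\bx_Q)>0$, and put
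\begin{equation}\label{eq:radii}
 \Lambda_Q=\frac{4\pi\nu}{d^2\rho(\bx_Q)},\qquad a_Q=d\,e^{-\Lambda_Q}.
\end{equation}
The obstacle $D(\rho,d)$ is the union of the closed disks $D_Q$ with center $\bx_Q$ and radius $a_Q$.
\end{assumption}

For small $d$, these disks are disjoint and contained in $B_R$.

\subsection{The effective equation and the main result}
The effective equation associated with the cloud is
\begin{equation}\label{eq:eff}
 -\nu\Delta U+U\cdot\nabla U+\nabla P+\rho U=f,\qquad \dv U=0\qquad\text{in }\R^2.
\end{equation}
The small force $f$ is auxiliary. It will absorb the error made in replacing the disks by $\rho$.

\begin{theorem}\label{thm:main}
For every integer $N\ge1$ there are $R,\nu_0>0$ with the following property. For each $0<\nu\le\nu_0$, there are a density $\rho$ as in Assumption~\ref{ass:cloud} and $d_0>0$ such that, for all $0<d<d_0$, problem \eqref{eq:NS} with $D=D(\rho,d)$ has at least $2^N$ distinct symmetric solutions.
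\end{theorem}

\begin{corollary}
Fix $N\ge1$. For all sufficiently small $\nu$, there is an obstacle in the unit disk for which \eqref{eq:NS} has at least $2^N$ solutions. For any viscosity and any nonzero velocity at infinity, there is an obstacle with at least $2^N$ steady flows.
\end{corollary}
\begin{proof}
If $u$ solves \eqref{eq:NS} and $c,\lambda>0$, then $c\,u(\bx/\lambda)$ is a flow past $\lambda D$ with viscosity $c\lambda\nu$ and limit $ce_1$. The equations are also invariant under rotations.
\end{proof}

Let us describe the mechanism. A screen of strength $\epsilon$, striped with wavelength of order $\epsilon^2$, leaves streaks of size $\epsilon$ in the stream. These cross a second striped screen further downstream. The mean force there contains a term of size $\epsilon^2$ which depends on the relative phase of the streaks and the stripes, as in a moir\'e pattern. This force displaces the streamlines by an amount of order $\epsilon^2$, and hence changes that phase by an amount of order one. If the second screen is swept back, the feedback is positive and there are two states.

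Section~\ref{sec:drag} reduces \eqref{eq:NS} to \eqref{eq:eff}. Section~\ref{sec:stream} solves \eqref{eq:eff} in streamline coordinates, uniformly in $\nu$. We compute the feedback in Section~\ref{sec:screens}, construct $\rho$ in Section~\ref{sec:density}, and conclude in Section~\ref{sec:proof}. Besides Schauder's fixed point theorem, we use standard facts on the Stokes system \cite[Chapters III and IV]{Galdi}: the existence of the pressure for weak solutions, regularity up to a smooth boundary, and the interior estimate
\begin{equation}\label{eq:interior}
 \|w\|_{W^{2,r}(O')}+\|\nabla q\|_{L^r(O')}\le C\bigl(\|G\|_{L^r(O)}+\|w\|_{W^{1,r}(O)}\bigr).
\end{equation}
Here $-\nu\Delta w+\nabla q=G$ and $\dv w=0$ in a bounded domain $O$, $O'\Subset O$ and $1<r<\infty$.

\begin{remark}
The obstacle has many components and is constructed for the purpose. We make no claim about a prescribed body such as a single disk, about three dimensions, or about the stability of the solutions.
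\end{remark}

\section{The drag of the cloud}\label{sec:drag}

In this section $\nu$, $\rho$ and $R$ are fixed, and the constants may depend on them. We write $D=D(\rho,d)$ and $B=B_{3R}$, and we take $d$ small. Note that $\Lambda_Q\ge cd^{-2}$.

\subsection{A single disk}
We begin by spreading the drag of one disk over its cell.

\begin{lemma}\label{lem:single}
For $c\in\R^2$ there is a divergence-free field $w_{Q,c}\in H^1_0(Q)$, linear in $c$ and equal to $c$ on $D_Q$, with $\|\nabla w_{Q,c}\|_{L^2}\le Cd|c|$. There is also a field $\Phi_{Q,c}$ such that
\[
 \|\Phi_{Q,c}\|_{L^\infty}\le C|c|,\qquad \int_Q\Phi_{Q,c}=d^2\rho(\bx_Q)c,\qquad
 \nu\int_Q\nabla w_{Q,c}:\nabla\phi=-\int_Q\Phi_{Q,c}\cdot\phi
\]
for every divergence-free $\phi\in H^1(Q)$ vanishing on $D_Q$.
\end{lemma}
\begin{proof}
Take $\bx_Q=0$ and $r=|\bx|$, and drop the index $Q$. Set $\gamma=1$ for $r\le a$ and
\[
 \gamma(r)=\frac1\Lambda\Bigl(\log\frac dr+\frac12-\frac{a^2}{2r^2}\Bigr)\qquad\text{for }r\ge a.
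\]
Then $\gamma(a)=1$ and $\gamma'(a)=0$. Let $\Psi=\gamma(r)(c_1y-c_2x)$. For $r>a$, the field $\nabla^\perp\Psi$ is the sum of a constant, a decaying harmonic gradient, and the Stokeslet
\[
 \Lambda^{-1}\bigl(-c\log r+r^{-2}(c\cdot\bx)\bx\bigr).
\]
It therefore solves the Stokes system of unit viscosity, with $q=2\Lambda^{-1}r^{-2}c\cdot\bx$. The integral of $\partial_r\nabla^\perp\Psi-q\bx/r$ over any circle $r=\mathrm{const}>a$ equals $-4\pi c/\Lambda$.

Choose a smooth $\omega$ equal to $1$ on $[0,1/4]$ and to $0$ on $[1/3,\infty)$. Put
\[
 w=\nabla^\perp\bigl(\omega(r/d)\Psi\bigr),\qquad
 \Phi=\nu\one_{\{r>a\}}\bigl(\Delta w-\nabla(\omega(r/d)q)\bigr).
\]
We have $|\nabla w|\le C|c|/(\Lambda r)$ for $r>a$, so that $\|\nabla w\|_{L^2}^2\le C|c|^2/\Lambda\le Cd^2|c|^2$. The field $\Phi$ is supported in $d/4\le r\le d/3$ and is bounded by $C|c|/(\Lambda d^2)\le C|c|$. By the divergence theorem, its integral is $4\pi\nu c/\Lambda=d^2\rho(\bx_Q)c$. The last identity follows by integration by parts.
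\end{proof}

\begin{lemma}\label{lem:cloud}
There is a linear map $\cW_d$ from divergence-free fields $U\in C^1(\overline B)$ to divergence-free fields in $H^1_0(B_R)$, preserving symmetry, such that $\cW_dU=U$ on $D$ and
\begin{gather*}
 \|\nabla\cW_dU\|_{L^2}+d^{-1}\|\cW_dU\|_{L^2}\le C\|U\|_{C^1},\\
 \Bigl|\nu\int_B\nabla\cW_dU:\nabla\phi+\int_B\rho U\cdot\phi\Bigr|\le Cd\|U\|_{C^1}\|\phi\|_{H^1}
\end{gather*}
for every divergence-free $\phi\in H^1(B)$ vanishing on $D$.
\end{lemma}
\begin{proof}
Let $\|U\|_{C^1}\le1$, and let $\Psi_Q$ be the stream function of $U-U(\bx_Q)$ which vanishes at $\bx_Q$. On each square containing a disk, set
\[
 \cW_dU=w_{Q,U(\bx_Q)}+\nabla^\perp\Bigl(\omega\Bigl(\frac{|\bx-\bx_Q|}{4a_Q}\Bigr)\Psi_Q\Bigr),
\]
and set $\cW_dU=0$ elsewhere. The second term is $O(a_Q)$ in $H^1$. There are $O(d^{-2})$ squares and $a_Q\le de^{-c/d^2}$, so these terms together are $O(d)$ in $H^1$. The first estimate follows from Lemma~\ref{lem:single} and Poincar\'e's inequality on each square.

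For every square meeting $\supp\rho$, the field $\rho U-\Phi_{Q,U(\bx_Q)}$ is bounded and has mean value $O(d)$ on $Q$; here $\Phi=0$ if $Q$ contains no disk. By Poincar\'e's inequality, its pairing with $\phi$ on $Q$ is at most $Cd^2\|\phi\|_{H^1(Q)}$. Summation and Cauchy--Schwarz give the second estimate.
\end{proof}

\subsection{Reduction to the effective equation}
Let $\cU_M$ be the set of symmetric divergence-free fields on $B$ with $\|U\|_{C^1(\overline B)}+\|U\|_{H^2(B)}\le M$.

\begin{proposition}\label{prop:reduction}
For each $M$ there are $C_M,d_M>0$ such that the following holds for $d<d_M$. To every $U\in\cU_M$ one can assign symmetric fields $z[U],f[U]\in H^1$, supported in $\overline B_{2R}$, with
\begin{equation}\label{eq:residual}
 \|z[U]\|_{L^2}+\|f[U]\|_{L^2}\le C_Md,\qquad \|f[U]\|_{H^1}\le C_M.
\end{equation}
The map $U\mapsto f[U]$ is continuous from the $C^1$ topology to $L^2$. If $U$ is the restriction of a $C^1$ solution of \eqref{eq:eff} with $f=f[U]$, then $u=U+z[U]$ is smooth up to $\partial D$ and satisfies the first two lines of \eqref{eq:NS}.
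\end{proposition}
\begin{proof}
Put $\cN(w)=-\nu\Delta w+U\cdot\nabla w+w\cdot\nabla U+w\cdot\nabla w$. We first look for a divergence-free $w\in H^1_0(B)$ such that
\begin{equation}\label{eq:local}
 \cN(w)+Mw+\nabla q=\rho U\quad\text{in }B\setminus D,\qquad w=-U\quad\text{on }D.
\end{equation}
Write $w=v-\cW_dU$, where $v$ belongs to the space of divergence-free fields in $H^1_0(B)$ vanishing on $D$. Thanks to the added term $Mw$, the form
\[
 \mathfrak a(v,\phi)=\int_B\nu\nabla v:\nabla\phi+(Mv+U\cdot\nabla v+v\cdot\nabla U)\cdot\phi
\]
satisfies $\mathfrak a(v,v)\ge\nu\|\nabla v\|_{L^2}^2$. The weak form of \eqref{eq:local} is
\[
 \mathfrak a(v,\phi)=\int_B\rho U\cdot\phi+\mathfrak a(\cW_dU,\phi)+\int_B(w\otimes w):\nabla\phi.
\]
By Lemma~\ref{lem:cloud}, after an integration by parts in the transport term, the first two terms on the right add up to $O(d)\|\phi\|_{H^1}$. Also,
\[
 \|\cW_dU\|_{L^4}^2\le C\|\cW_dU\|_{L^2}\|\nabla\cW_dU\|_{L^2}\le Cd.
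\]
The contraction principle therefore gives a unique solution in a ball $\|v\|_{H^1}\le Cd$. It is symmetric and depends continuously on $U\in C^1$. We obtain
\[
 \|w\|_{H^1(B)}\le C,\qquad \|w\|_{L^2(B)}+\|w\|_{H^1(B\setminus B_R)}\le Cd.
\]
Apply \eqref{eq:interior} in $B\setminus\overline B_R$, first with $r=3/2$ and then with $r=2$. On the annulus $O=B_{2R}\setminus\overline B_{3R/2}$, this gives $\|w\|_{H^2(O)}+\|q\|_{H^1(O)}\le Cd$, if $q$ is normalized to have mean zero on $O$.

Let $w=\nabla^\perp\varphi$ with $\varphi\in H_0^2(B)$. Choose a smooth radial $\zeta$, equal to $1$ on $B_{3R/2}$ and supported in $\overline B_{2R}$. Define
\[
 z=\nabla^\perp(\zeta\varphi),\qquad
 f=M\zeta w+\bigl[\zeta\cN(w)-\cN(z)-q\nabla\zeta\bigr].
\]
The bracket is supported in $\overline O$. The second derivatives of $w$ cancel in it, so it involves only $\varphi$, $w$, $\nabla w$, $q$, $U$ and $\nabla U$. Its $H^1$ norm is thus $O(d)$. This proves \eqref{eq:residual}, and the continuity of $f[U]$ follows from that of $w$ and $q$.

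Finally, \eqref{eq:local} gives $\cN(z)+\nabla(\zeta q)=\rho U-f$ outside $D$. Adding this to \eqref{eq:eff} shows that $U+z$ is a weak solution of the Navier--Stokes system outside $D$. It vanishes on $D$, and it is smooth up to $\partial D$ by Stokes regularity.
\end{proof}

\section{Solvability in streamline coordinates}\label{sec:stream}

In Sections~\ref{sec:stream}--\ref{sec:density}, all constants are independent of $\nu\in(0,1]$.

\subsection{The transformed equation}
Let $V(x,\psi)$ be a symmetric divergence-free $C^1$ field with $|V|\le1/2$. Put
\[
 \eta(x,\psi)=-\int_0^\psi V_1(x,\psi')\dd\psi',\qquad J=1-V_1.
\]
Then $\eta$ is odd, $\nabla\eta=(V_2,-V_1)$, and $(x,\psi)\mapsto(x,\psi+\eta)$ is a $C^2$ diffeomorphism of the plane. The second component of its inverse is the stream function of the symmetric field $U$ given by
\begin{equation}\label{eq:U}
 U(x,\psi+\eta)=e_1+V/J.
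\end{equation}
Thus $\eta$ is the displacement of the streamlines. The physical derivatives become $\partial_x-J^{-1}V_2\partial_\psi$ and $J^{-1}\partial_\psi$, and $JU\cdot\nabla$ becomes $\partial_x$. Set $p=P(x,\psi+\eta)$ and
\begin{equation}\label{eq:gh}
 g=J\rho(x,\psi+\eta),\qquad h=Jf(x,\psi+\eta).
\end{equation}
After multiplication by $J$, equation \eqref{eq:eff} is equivalent to
\begin{equation}\label{eq:mises}
 \partial_xV-\nu\Delta V+\nabla p
 =-ge_1+h-\frac{gV}J-\partial_x\Bigl(\frac{V_1V}J\Bigr)+(V\cdot\nabla p)e_1+\nu\cR(V).
\end{equation}
Here all derivatives are taken in $(x,\psi)$. The expression $\cR(V)$ is a finite sum of terms $c_1(V)\partial_i\partial_jV_k$ and $c_2(V)\partial_iV_k\partial_jV_l$, where $c_1,c_2$ are polynomials in $V$ and $1/J$, and $c_1(0)=0$. For the moment we regard $g$ and $h$ as data and disregard \eqref{eq:gh}.

\subsection{Estimates uniform in the viscosity}
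Write $G(x,\psi)=\int\widehat G(x,\xi)e^{\ii\xi\psi}\dd\xi$ and set
\[
 n_G(\xi)=\|\widehat G(\cdot,\xi)\|_{L^1_x},\qquad
 \|G\|_{\cY}=\|n_G\|_{L^1}+\|n_G\|_{L^2}.
\]
For a pair $\bV=(V,\nabla p)$, set
\[
 [\bV](\xi)=\|\widehat V\|_{L^\infty_x}+\|\partial_x\widehat V\|_{L^1_x}+\|\widehat{\nabla p}\|_{L^1_x}
 +\nu\|\widehat{\nabla^2V}\|_{L^1_x}+\nu^{1/2}\|\widehat{\nabla V}\|_{L^2_x},
\]
and $\|\bV\|_{\cX}=\|[\bV]\|_{L^1}+\|[\bV]\|_{L^2}$. The Banach spaces $\cY$ and $\cX$ are defined by these norms, with the condition $\dv V=0$ in $\cX$. We denote by $A$ the Wiener algebra in $\psi$, with $\|v\|_A=\|\widehat v\|_{L^1}$.

For almost every $\xi$, the function $\widehat V(\cdot,\xi)$ lies in $W^{2,1}(\R)$. Hence, if $\bV\in\cX$, then $V$ is of class $C^1$, tends to zero uniformly at infinity by the Riemann--Lebesgue lemma, and satisfies
\begin{equation}\label{eq:embed}
 \sup_x\|V(x,\cdot)\|_A+\nu\|\nabla V\|_{L^\infty}+\nu^{1/2}\|\nabla V\|_{L^2(\R^2)}\le C\|\bV\|_{\cX}.
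\end{equation}
The next lemma is proved in Appendix~\ref{sec:aux}.

\begin{lemma}\label{lem:oseen}
The system $\partial_xV-\nu\Delta V+\nabla p=G$, $\dv V=0$ has a solution operator $\cO_\nu:\cY\to\cX$ with $[\cO_\nu G]\le Cn_G$. It commutes with translations and preserves symmetry. The velocity is $\widehat V(\cdot,\xi)=l_\nu(\cdot,\xi)*\widehat G(\cdot,\xi)$, where
\[
 |l_\nu|\le C,\qquad |l_\nu(x,\xi)|\le Ce^{-|\xi||x|/2}\quad\text{for }x<0.
\]
As $\nu\to0$, the entry $(l_\nu)_{11}$ converges pointwise, for $x\xi\ne0$, to
\begin{equation}\label{eq:l0}
 l_0(x,\xi)=\one_{\{x>0\}}-\tfrac12\sgn(x)e^{-|\xi||x|}.
\end{equation}
\end{lemma}

For $g\in\cY$, let $(W,\nabla\pi)=\cO_\nu(-ge_1)$ and define
\begin{equation}\label{eq:Q}
 \cQ_\nu[g]=-gW-\partial_x(W_1W)+(W\cdot\nabla\pi)e_1+\nu\cR_2(W),
\end{equation}
where $\cR_2$ is the quadratic part of $\cR$. We write $\cQ_\nu[g,g']$ for the associated symmetric bilinear map.

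\begin{proposition}\label{prop:small}
There is $\epsilon_0>0$ such that, if $\|g\|_{\cY}+\|h\|_{\cY}\le\epsilon_0$, equation \eqref{eq:mises} has a unique small solution $\bV\in\cX$. It satisfies $|V|\le1/2$, vanishes for $g=h=0$, and is a Lipschitz function of $(g,h)$, uniformly in $\nu$. It is symmetric if $g$ is even and $h$ is symmetric. Moreover,
\begin{gather}
 \bigl\|\bV-\cO_\nu\bigl(-ge_1+\cQ_\nu[g]\bigr)\bigr\|_{\cX}\le C\bigl(\|g\|_{\cY}^3+\|h\|_{\cY}\bigr),\label{eq:taylor}\\
 n_{\cQ_\nu[g,g']}\le C\,n_g*n_{g'}.\label{eq:bilinear}
\end{gather}
\end{proposition}
\begin{proof}
Expand $1/J$ in powers of $V_1$. Each of the last four terms of \eqref{eq:mises} becomes a series of monomials of degree at least two in $(g,\bV)$. Every monomial is a product of components of $V$ with exactly one of the factors
\[
 g,\qquad \partial_xV,\qquad \nabla p,\qquad \nu\nabla^2V,\qquad \nu\,\nabla V\otimes\nabla V.
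\]
By H\"older's inequality in $x$, the function $n_G$ of a monomial $G$ is bounded by a convolution of copies of $[\bV]$ and at most one copy of $n_g$. Since $L^1\cap L^2$ is an algebra under convolution, the series converge in $\cY$ near the origin, uniformly in $\nu$. Lemma~\ref{lem:oseen} and the contraction principle give the solution and its Lipschitz dependence. Symmetry follows from uniqueness. Substituting
\[
 \bV=\cO_\nu(-ge_1)+O\bigl(\|g\|_{\cY}^2+\|h\|_{\cY}\bigr)
\]
into the nonlinear terms gives \eqref{eq:taylor}. The same convolution bound gives \eqref{eq:bilinear}.
\end{proof}

\section{The response to striped screens}\label{sec:screens}

\subsection{The displacement operator}
For $G\in\cY$, let $\cD_\nu G=-\int_0^\psi V_1$, where $V$ is the velocity of $\cO_\nu G$. Since $|e^{\ii\xi\psi}-1|/|\xi|\le\min\{|\psi|,2/|\xi|\}$, Lemma~\ref{lem:oseen} gives, on any bounded set $S$,
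\begin{equation}\label{eq:high}
 |\cD_\nu G|\le C_S\int\frac{n_G(\xi)}{1+|\xi|}\dd\xi.
\end{equation}
If $G$ is supported in $\{x\ge T\}$ and $T$ is large, it also gives, on $S$,
\begin{equation}\label{eq:far}
 |\cD_\nu G|\le C_S\int e^{-|\xi|T/4}n_G(\xi)\dd\xi\le C_ST^{-1/2}\|G\|_{\cY}.
\end{equation}
For scalar $F\in\cY$, the functions $\cD_\nu(-Fe_1)$ are uniformly Lipschitz. By dominated convergence they converge locally uniformly as $\nu\to0$. We denote the limit by $\cK F$. It is smooth if $F\in C_c^\infty$.

Inverting the Fourier transform in \eqref{eq:l0} and integrating in $\psi$ gives the kernel
\[
 E_0(X,Y)=\tfrac12\one_{\{X>0\}}\sgn Y-\frac1{2\pi}\arctan\frac YX
 =\tfrac14\sgn Y+\frac1{2\pi}\arctan\frac XY.
\]
Thus, if $F\in\cY$ is even, bounded and compactly supported, then $\cK F$ is odd and, for $\bz=(x,\psi)$ with $\psi>0$,
\begin{equation}\label{eq:kernel}
 \begin{split}
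 \cK F(\bz)&=\int_{\{\psi'>0\}}E(\bz,\bz')F(\bz')\dd\bz',\\
 E(\bz,\bz')&=\tfrac12\one_{\{\psi>\psi'\}}+\frac1{2\pi}\arctan\frac{x-x'}{\psi-\psi'}
 +\frac1{2\pi}\arctan\frac{x-x'}{\psi+\psi'}.
 \end{split}
\end{equation}
In particular, $|E|\le1$.

\subsection{The mean force}
For a complex function $b\in\cY$, define
\begin{equation}\label{eq:Fb}
 Z(x,\psi)=\int_{-\infty}^xb(x',\psi)\dd x',\qquad F_b=\tfrac12\re(b\overline Z)\in\cY.
\end{equation}

\begin{lemma}\label{lem:moire}
Let $m,b\in\cY$, with $m$ real. Suppose that $\ell_j\to0$, $\nu_j/\ell_j^2\to0$ and
\[
 \bigl\|g_j-m-\re(be^{\ii\psi/\ell_j})\bigr\|_{\cY}\to0.
\]
Then $\cD_{\nu_j}\bigl(\cQ_{\nu_j}[g_j]-\cQ_{\nu_j}[m]\bigr)\to\cK F_b$ locally uniformly.
\end{lemma}
\begin{proof}
We drop the index $j$. Multiplication by $e^{\ii\psi/\ell}$ is an isometry of $\cY$. By \eqref{eq:bilinear}, \eqref{eq:high} and density, we may therefore assume that $\widehat m,\widehat b\in C_c^\infty(\R^2)$ and that $g=m+\gamma$, where $\gamma=\re(be^{\ii\psi/\ell})$. The term $\cQ_\nu[m,\gamma]$ is bounded in $\cY$ and has frequencies $|\xi|\ge1/(2\ell)$. By \eqref{eq:high}, it contributes $O(\ell)$. It remains to treat $\cQ_\nu[\gamma]$.

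Let $(W,\nabla\pi)=\cO_\nu(-\gamma e_1)$. Then $\nabla\pi=-\nabla\Delta^{-1}\partial_x\gamma$. At frequency $\xi$, the kernel of $\nabla\Delta^{-1}$ has $L^1_x$ norm at most $C/|\xi|$, so $\|\nabla\pi\|_{\cY}\le C\ell$. Let $k_\nu$ be the kernel of $(\partial_x-\nu\Delta)^{-1}$ given in \eqref{eq:k}, and put $\widehat w=-k_\nu*\widehat\gamma$. By \eqref{eq:kbounds}, the pair $(W,\nabla\pi)$ differs from $(we_1,0)$ by $O(\ell)$ in the norm of $\cX$. Hence
\[
 \cQ_\nu[\gamma]=-\bigl(\gamma w+\partial_x(w^2)\bigr)e_1+\nu\cR_2(we_1)+O(\ell)\qquad\text{in }\cY.
\]

Fix $T$ so large that $b=0$ for $x\ge T$, and let $\one_T=\one_{\{x<T\}}$. We have $|k_\nu|\le\min\{1,e^x\}$. Letting the derivatives fall on $\gamma$, we find, for $i\le2$,
\[
 \|\widehat{\nabla^iw}\|_{L^\infty_x}+\|\one_T\widehat{\nabla^iw}\|_{L^1_x}\le C_T\ell^{-i},
\]
with $\xi$ ranging over a set of bounded measure. Consequently $\nu\one_T\cR_2(we_1)$ and $\one_T(\partial_xw+\gamma)=\nu\one_T\Delta w$ are $O(\nu/\ell^2)$ in $\cY$. Integrating from $x=-\infty$, we can replace $w$ by $-\re(Ze^{\ii\psi/\ell})$ on $\{x<T\}$. This yields, in $\cY$,
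\begin{align*}
 \one_T\cQ_\nu[\gamma]&=\gamma w\,e_1+o(1)\\
 &=-F_be_1-\tfrac12\re\bigl(bZe^{2\ii\psi/\ell}\bigr)e_1+o(1).
\end{align*}
The first term on the last line contributes $\cK F_b$ in the limit. The second contributes $O(\ell)$ by \eqref{eq:high}. Finally, $(1-\one_T)\cQ_\nu[\gamma]$ is bounded in $\cY$ independently of $T$, so it contributes $O(T^{-1/2})$ by \eqref{eq:far}. Let $j\to\infty$ and then $T\to\infty$.
\end{proof}

\subsection{Screens with two states}
Fix $N$. We use $N$ upstream screens $S_{1,k}$ and $N$ swept screens $S_{2,k}$, which are disjoint compact subsets of $\{\psi>0\}$. Given an odd function $\theta^0$, a number $\delta>0$ and $\tau\in\{-1,1\}^N$, let $\Sigma_\tau$ be the set of continuous odd functions $\theta$ such that, for all $k$,
\begin{equation}\label{eq:sector}
 |\theta-\theta^0|\le\delta\ \text{ on }S_{1,k},\qquad
 \tfrac1{20}\le\tau_k(\theta-\theta^0)\le\pi-\tfrac1{20}\ \text{ on }S_{2,k}.
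\end{equation}

\begin{lemma}\label{lem:design}
One can choose the screens, a smooth $\theta^0$, the number $\delta$, and a function $\fb\in C_c^\infty(\R^2)$ with $\fb(x,-\psi)=\overline{\fb(x,\psi)}$, so that the following holds. The screens lie in $\supp\fb$. If $\theta\in\Sigma_\tau$ and $b=\fb e^{\ii\theta}\in\cY$, then $\cK F_b$ satisfies all the inequalities \eqref{eq:sector} strictly.
\end{lemma}
\begin{proof}
We define all functions for $\psi>0$ and extend them by parity. Let $H_k=10^4+10k$, and let $L$ be large. Consider the segment
\[
 I_k=\{(-2kL+100r,\,H_k+r):0\le r\le1\}.
\]
For distinct points of $I_k$, the second term of $E$ in \eqref{eq:kernel} is $(2\pi)^{-1}\arctan100\in(0.2484,0.2485)$. The third has modulus less than $0.0008$. Thus
\begin{equation}\label{eq:Erange}
 0.2476<E<0.7493.
\end{equation}
Let $\beta_k\ge0$ be a mollification, at scale $r_0$, of the uniform measure of mass $4.1$ on $I_k$. Put $S_{2,k}=\supp\beta_k$. For $\bz,\bz'\in S_{2,k}$ with $|\psi-\psi'|\ge\sqrt{r_0}$, the bounds \eqref{eq:Erange} hold up to $O(\sqrt{r_0})$. The remaining points $\bz'$ have $\beta_k$-mass $O(\sqrt{r_0})$. Since
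\[
 4.1\cdot0.2476\cdot\sin\tfrac1{20}>0.0507,\qquad 4.1\cdot0.7493<3.073,
\]
we can fix $r_0<1$, independently of $L$, such that
\begin{equation}\label{eq:positive}
 0.0505\le\int E(\bz,\bz')\beta_k(\bz')v(\bz')\dd\bz'\le3.08
\end{equation}
whenever $\bz\in S_{2,k}$ and $\sin\frac1{20}\le v\le1$. This interval lies strictly inside $[\frac1{20},\pi-\frac1{20}]$.

Choose nonnegative functions $\alpha\in C_c^\infty(-1,0)$ and $\omega_1\in C_c^\infty(-2,3)$, with $\int\alpha=1$ and $\omega_1=1$ on $[-1,2]$. For $0<t<1$, put
\[
 m_{1,k}=\frac2t\,\alpha\bigl(x+(2k+1)L\bigr)\,\omega_1(\psi-H_k),\qquad S_{1,k}=\supp m_{1,k}.
\]
With $m_1=\sum_km_{1,k}$ and $\beta=\sum_k\beta_k$, define
\[
 F^0=\tfrac12m_1\int_{-\infty}^xm_1\dd x',\qquad \theta^0=\cK F^0,\qquad
 \fb=(m_1-\ii t\beta)e^{-\ii\theta^0}.
\]
Below, $C$ is independent of $t$, $\delta$ and $L$. Note that $\int F^0\le Ct^{-2}$.

Let $\theta\in\Sigma_\tau$ and $\Theta=\theta-\theta^0$, so that $b=(m_1-\ii t\beta)e^{\ii\Theta}$. Different values of $k$ occupy disjoint ranges of $\psi$. Write $\Theta'=\Theta(x',\psi)$. On $S_{1,k}$, formula \eqref{eq:Fb} gives
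\[
 F_b=\tfrac12m_1\int_{-\infty}^xm_1\cos(\Theta-\Theta')\dd x',\qquad\text{so}\qquad |F_b-F^0|\le2\delta^2F^0.
\]
On $S_{2,k}$ it gives
\[
 F_b=\beta\int\alpha\bigl(x'+(2k+1)L\bigr)\sin(\Theta-\Theta')\dd x'
 +\frac{t^2}2\beta\int_{-\infty}^x\beta\cos(\Theta-\Theta')\dd x'.
\]
Hence $|F_b-\beta\sin\Theta|\le(\delta+Ct^2)\beta$ there.

Suppose now that $\bz'\in S_{2,k}$ and that $\bz$ lies on any other screen. Either $x-x'\le-L/2$, or $x-x'\ge L/2$ and $\psi<\psi'$. In both cases \eqref{eq:kernel} gives $|E(\bz,\bz')|\le C/L$. Since $\cK F_b-\theta^0=\cK(F_b-F^0)$, we obtain
\begin{align*}
 |\cK F_b-\theta^0|&\le C\bigl(\delta^2t^{-2}+L^{-1}\bigr)&&\text{on }S_{1,k},\\
 \Bigl|\cK F_b-\theta^0-\int E\,\beta_k\sin\Theta\Bigr|&\le C\bigl(\delta+t^2+\delta^2t^{-2}+L^{-1}\bigr)&&\text{on }S_{2,k}.
\end{align*}
On $S_{2,k}$ we have $\sin\frac1{20}\le\tau_k\sin\Theta\le1$, so \eqref{eq:positive} applies. Choose $t$ small, then $\delta$ small, and then $L$ large. The first error is then less than $\delta$ and the second is less than $10^{-4}$, which proves the lemma.
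\end{proof}

\section{A class of densities}\label{sec:density}

\subsection{Definition of the density}
Fix the objects of Lemma~\ref{lem:design}. Choose an even $m_0\in C_c^\infty(\R^2)$ with $m_0\ge|\fb|+|\partial_\psi\fb|$, and $R$ with $\supp m_0\subset B_{R-1}$. Let $\Omega=[-3R,3R]^2$, and let $\chi$ be an even smooth function, supported in $\Omega$ and equal to $1$ on $[-R,R]^2$.

For small $\epsilon>0$ and $0<\nu\le\epsilon^5$, let $\bV_*$ be the solution of \eqref{eq:mises} with $g=g_*=\epsilon m_0$ and $h=0$. Denote its displacement by $\eta_*$, its physical velocity by $U_*$, and its stream function by $\psi_*(x,y)$. Thus $\psi_*(x,\psi+\eta_*)=\psi$. The Lipschitz estimate of Proposition~\ref{prop:small}, applied to the translates of $g_*$, shows that $|V_*|+|\nabla V_*|\le C\epsilon$. Hence
\begin{equation}\label{eq:base}
 |U_*-e_1|+|\nabla U_*|\le C\epsilon.
\end{equation}
Define
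\begin{equation}\label{eq:rho}
 \begin{split}
 \cM(x,s)&=\epsilon\int_0^sm_0(x,s')\dd s'+\epsilon^3\im\bigl(\fb(x,s)e^{\ii s/\epsilon^2}\bigr),\\
 \rho(x,y)&=\partial_y\bigl[\cM(x,\psi_*(x,y))\bigr].
 \end{split}
\end{equation}
The function $\cM$ is odd, and
\begin{equation}\label{eq:Ms}
 \partial_s\cM=\epsilon m_0+\epsilon\re\bigl(\fb e^{\ii s/\epsilon^2}\bigr)+\epsilon^3\im\bigl(\partial_s\fb\,e^{\ii s/\epsilon^2}\bigr)\ge0.
\end{equation}
Since $\rho=U_{*,1}\,\partial_s\cM(x,\psi_*)$, the density satisfies Assumption~\ref{ass:cloud} for small $\epsilon$.

\subsection{Invariant sets for the phase}
Our unknown is the shift $\vartheta$ of the streamlines relative to the base flow, in units of $\epsilon^2$. For $K\ge1$, let $\cC_\tau$ be the set of $\vartheta\in C^1(\R^2)\cap\Sigma_\tau$, supported in $\Omega$, with the following two properties.
\begin{enumerate}
\item[(i)] $\vartheta=\theta+\sigma$, where $\theta\in H^1$ and $\sigma$ are continuous and supported in $\Omega$, and
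\[
 \operatorname*{ess\,sup}_x\|\nabla\theta(x,\cdot)\|_{L^2}\le K,\qquad \sup_x\|\sigma(x,\cdot)\|_A\le\epsilon^{1/2}.
\]
\item[(ii)] $\sup_x\|\epsilon^2\partial_\psi\vartheta(x,\cdot)\|_A\le\epsilon^{1/2}$.
\end{enumerate}
The set $\cC_\tau$ is convex. For $K$ large and $\epsilon$ small, it contains a fixed smooth function. The functions $\theta$ in (i) are bounded in $C^{1/2}$ by \eqref{eq:carlson}. Together with Fatou's lemma for the norm of $A$, this shows that $\cC_\tau$ is closed in $C^1$.

Given $\vartheta\in\cC_\tau$ and a symmetric $h\in\cY$, put
\begin{equation}\label{eq:g}
 s=\psi+\epsilon^2\vartheta,\qquad g=\partial_\psi\bigl[\cM(x,s)\bigr].
\end{equation}
Let $\bV$ be the solution of \eqref{eq:mises} with these data, and let $\eta$ be its displacement. We define
\begin{equation}\label{eq:T}
 \cT(\vartheta,h)=\epsilon^{-2}\chi\bigl[\psi_*(x,\psi+\eta)-\psi\bigr].
\end{equation}

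\begin{proposition}\label{prop:invariant}
There are $K$ and $\epsilon$ such that, for all $0<\nu\le\epsilon^5$ and all $\tau$, the following holds. If $\vartheta\in\cC_\tau$ and $h$ is symmetric with $\|h\|_{\cY}\le\epsilon^3$, then $\cT(\vartheta,h)$ is well defined and belongs to $\cC_\tau$.
\end{proposition}
\begin{proof}
The constants $C$ are independent of $K$, the constants $C_K$ may depend on it, and $\epsilon$ is small in terms of $K$.

\emph{Step 1: the datum.} For $\mathfrak a\in\{m_0,\fb,\partial_s\fb\}$ and fixed $x$, the functions $\mathfrak a(x,s)$ and $\mathfrak a(x,s)e^{\ii\theta}$ have $L^2_\psi$ norm at most $C$ and $H^1_\psi$ norm at most $CK$. By \eqref{eq:carlson}, their norms in $A$ are at most $C\sqrt K$. We have
\[
 e^{\ii s/\epsilon^2}=e^{\ii\psi/\epsilon^2}e^{\ii\theta}e^{\ii\sigma},\qquad
 g=(\partial_s\cM)(x,s)\,(1+\epsilon^2\partial_\psi\vartheta).
\]
The factors $e^{\ii\sigma}$ and $1+\epsilon^2\partial_\psi\vartheta$ differ from $1$ by $O(\epsilon^{1/2})$ in $A$. Also, $|g|\le C\epsilon$ and $\supp g\subset\Omega$. Thus \eqref{eq:Ms} and \eqref{eq:Ybounds} give
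\begin{equation}\label{eq:gbounds}
 \|n_g\|_{L^1}\le C\epsilon\sqrt K,\qquad \|n_g\|_{L^2}\le C\epsilon.
\end{equation}
In particular, Proposition~\ref{prop:small} applies, and $\|\bV\|_{\cX}\le C_K\epsilon$. Moreover, $g=g_*+\partial_\psi\Gamma$, where
\[
 \Gamma=\epsilon^3\vartheta\int_0^1m_0(x,\psi+r\epsilon^2\vartheta)\dd r
 +\epsilon^3\im\bigl(\fb(x,s)e^{\ii s/\epsilon^2}\bigr).
\]
This function is odd and supported in $\Omega$. The same estimates give $\|\Gamma\|_{\cY}\le C_K\epsilon^3$.

\emph{Step 2: the displacement.} Apply \eqref{eq:taylor} to $\bV$ and to $\bV_*$. We obtain
\begin{equation}\label{eq:split}
 \begin{split}
 \bV-\bV_*&=\cO_\nu(-\partial_\psi\Gamma\,e_1)+\bV',\\
 \bV'&=\cO_\nu\bigl(\cQ_\nu[g]-\cQ_\nu[g_*]\bigr)+O(C_K\epsilon^3)\qquad\text{in }\cX.
 \end{split}
\end{equation}
Let $\eta-\eta_*=\eta_1+\eta_2$ be the corresponding decomposition. Since $\Gamma$ is odd, $\eta_1$ is the first velocity component of $\cO_\nu(\Gamma e_1)$. Hence
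\begin{equation}\label{eq:eta1}
 \sup_x\|\eta_1(x,\cdot)\|_A\le C_K\epsilon^3.
\end{equation}
Next, $\nabla\eta_2=(V_2',-V_1')$. By \eqref{eq:bilinear}, Young's inequality $L^1*L^2\subset L^2$, and \eqref{eq:gbounds},
\begin{equation}\label{eq:eta2}
 \sup_x\|\nabla\eta_2(x,\cdot)\|_{L^2}\le C\|[\bV']\|_{L^2}\le C\epsilon^2\sqrt K+C_K\epsilon^3.
\end{equation}

\emph{Step 3: conditions (i) and (ii).} By the mean value formula, $\cT(\vartheta,h)=\epsilon^{-2}\chi c\,(\eta_1+\eta_2)$, where
\[
 c=\int_0^1U_{*,1}\bigl(x,\psi+\eta_*+r(\eta-\eta_*)\bigr)\dd r.
\]
By \eqref{eq:base}, $|c-1|+|\nabla c|\le C\epsilon$. Put $\widetilde\sigma=\epsilon^{-2}\chi c\,\eta_1$ and $\widetilde\theta=\epsilon^{-2}\chi c\,\eta_2$. Using \eqref{eq:eta1}, \eqref{eq:eta2} and $\eta_2(x,0)=0$, we find
\[
 \sup_x\|\widetilde\sigma(x,\cdot)\|_A\le C_K\epsilon,\qquad
 \sup_x\|\nabla\widetilde\theta(x,\cdot)\|_{L^2}\le C\sqrt K+C_K\epsilon.
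\]
Fix $K$ so large that $C\sqrt K\le K/2$. Then (i) holds for small $\epsilon$. For (ii), differentiate \eqref{eq:T}:
\[
 \epsilon^2\partial_\psi\cT=\partial_\psi\chi\,\bigl[\psi_*(x,\psi+\eta)-\psi\bigr]
 +\chi\bigl[U_{*,1}(x,\psi+\eta)-1\bigr](1-V_1)-\chi V_1.
\]
The two brackets, multiplied by their cutoffs, have $H^1_\psi$ norm at most $C_K\epsilon$. Also, $\|V_1(x,\cdot)\|_A\le C_K\epsilon$. This proves (ii) for small $\epsilon$.

\emph{Step 4: the inequalities \eqref{eq:sector}.} Suppose that $\cT(\vartheta_j,h_j)\notin\Sigma_\tau$ along a sequence with $\epsilon_j\to0$ and $\nu_j\le\epsilon_j^5$. After extraction, the functions $\theta_j$ of (i) converge uniformly to some $\theta$. So do the $\vartheta_j$, and hence $\theta\in\Sigma_\tau$. Put $b=\fb e^{\ii\theta}$. The functions
\[
 m_0(x,s_j)-m_0(x,\psi),\qquad \fb(x,s_j)e^{\ii\theta_j}-b
\]
tend to zero uniformly and are bounded in $H^1_\psi$. By \eqref{eq:carlson}, they tend to zero in $A$, uniformly in $x$. Step 1 then shows that
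\[
 \bigl\|\epsilon_j^{-1}g_j-m_0-\re(be^{\ii\psi/\epsilon_j^2})\bigr\|_{\cY}\to0.
\]
Apply Lemma~\ref{lem:moire} with $\ell_j=\epsilon_j^2$, noting that $\nu_j/\ell_j^2\le\epsilon_j$. By \eqref{eq:split}, $\epsilon_j^{-2}\eta_{2,j}\to\cK F_b$ locally uniformly. In view of Step 3, $\cT(\vartheta_j,h_j)\to\cK F_b$ uniformly on the screens. By Lemma~\ref{lem:design}, this limit satisfies \eqref{eq:sector} strictly on these compact sets. This is a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}: The flows past the disks}\label{sec:proof}

Fix $K$ and $\epsilon$ as in Proposition~\ref{prop:invariant}, and put $\nu_0=\epsilon^5$. Fix $\nu\le\nu_0$ and define $\rho$ by \eqref{eq:rho}. From now on, constants may depend on all these choices, but not on $d$.

\subsection{The fixed point}
Let $\vartheta\in\cC_\tau$, and let $h$ be symmetric with $\|h\|_{\cY}\le\epsilon^3$ and $\|h\|_{L^2}\le1$. By \eqref{eq:embed}, the displacement $\eta$ is bounded in $C^2$ on bounded sets, and so is $\psi_*$. Hence $\|\cT(\vartheta,h)\|_{W^{2,\infty}}\le K_1$ for some $K_1$.

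The field $U$ given by \eqref{eq:U} is bounded in $C^1$. It solves the Navier--Stokes system in the plane with a force which is bounded in $L^2$. By \eqref{eq:interior}, $U\in\cU_M$ for some fixed $M$. For $d<d_M$, we can therefore define
\[
 \mathcal S(\vartheta,h)=J\,f[U](x,\psi+\eta),
\]
with $f[U]$ as in Proposition~\ref{prop:reduction}. This field is symmetric and supported in $\Omega$. By \eqref{eq:residual},
\[
 \|\mathcal S(\vartheta,h)\|_{H^1}\le K_2,\qquad \|\mathcal S(\vartheta,h)\|_{L^2}\le Cd.
\]

Let $\cH$ be the set of symmetric fields $h$, supported in $\Omega$, with $\|h\|_{H^1}\le K_2$ and $\|h\|_{L^2}\le\kappa$. By \eqref{eq:Ybounds}, we can fix $\kappa\le1$ so that $\|h\|_{\cY}\le\epsilon^3$ on $\cH$. For small $d$, the pair $(\cT,\mathcal S)$ maps
\[
 \{\vartheta\in\cC_\tau:\|\vartheta\|_{W^{2,\infty}}\le K_1\}\times\cH
\]
into itself. This set is nonempty, convex and compact in $C^1\times L^2$.

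On this set, $g$ and $h$ are bounded in $H^1$ and depend continuously on $(\vartheta,h)$ in $L^2$. By \eqref{eq:Ybounds}, they do so in $\cY$. Proposition~\ref{prop:small} and \eqref{eq:embed} show that $\eta\in C^2_{\mathrm{loc}}$ and $U\in C^1_{\mathrm{loc}}$ depend continuously on $(\vartheta,h)$. Thus $(\cT,\mathcal S)$ is continuous, and Schauder's theorem gives a fixed point $(\vartheta^\tau,h^\tau)$.

At the fixed point, $s=\psi_*(x,\psi+\eta)$ on $[-R,R]^2$. There, \eqref{eq:rho} and \eqref{eq:g} give
\[
 g=\partial_\psi\bigl[\cM(x,\psi_*(x,\psi+\eta))\bigr]=J\rho(x,\psi+\eta).
\]
Outside this square both sides vanish, since $\supp m_0\subset B_{R-1}$ and $\epsilon$ is small. Also, $h=Jf[U](x,\psi+\eta)$. Both relations \eqref{eq:gh} therefore hold, and the field $U=U^\tau$ solves \eqref{eq:eff} with $f=f[U^\tau]$.

By Proposition~\ref{prop:reduction},
\[
 u^\tau=U^\tau+z[U^\tau]
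\]
is smooth and satisfies the Navier--Stokes system outside $D(\rho,d)$, with the no-slip condition. It equals $U^\tau$ outside $\overline B_{2R}$. By \eqref{eq:U} and \eqref{eq:embed}, it tends uniformly to $e_1$ and has finite Dirichlet integral. Thus $u^\tau$ is a symmetric solution of \eqref{eq:NS}.

\subsection{Separation of the solutions}
Suppose that $\tau_k\ne\tau_k'$ for some $k$, and that $u^\tau=u^{\tau'}$ along a sequence $d\to0$. Both fields vanish on $D$, so \eqref{eq:residual} gives $\|U^\tau-U^{\tau'}\|_{L^2(B_{3R})}\le Cd$. These fields are bounded in $C^1$, and hence their difference tends to zero uniformly on $B_{3R}$. The same is true of the difference of their stream functions, which vanish on $\{y=0\}$.

Since the $y$-derivatives of the stream functions are bounded below, it follows that $\eta^\tau-\eta^{\tau'}\to0$ on $S_{2,k}$. By \eqref{eq:T}, $\vartheta^\tau-\vartheta^{\tau'}\to0$ there. But \eqref{eq:sector} gives
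\[
 |\vartheta^\tau-\vartheta^{\tau'}|\ge\tfrac1{10}\qquad\text{on }S_{2,k}.
\]
This contradiction shows that the $2^N$ solutions are distinct for all sufficiently small $d$, and proves Theorem~\ref{thm:main}.\qed

\appendix
\section{Auxiliary estimates}\label{sec:aux}

\subsection{The Oseen kernel}
\begin{proof}[Proof of Lemma~\ref{lem:oseen}]
Fix $\xi\ne0$, and put $\varkappa=(1+4\nu^2\xi^2)^{1/2}$ and $\lambda_\pm=(1\pm\varkappa)/(2\nu)$. The decaying solution of $k'-\nu k''+\nu\xi^2k=\delta_0$ is
\begin{equation}\label{eq:k}
 k_\nu(x)=\varkappa^{-1}e^{\lambda_-x}\quad(x>0),\qquad
 k_\nu(x)=\varkappa^{-1}e^{\lambda_+x}\quad(x<0).
\end{equation}
Note that $\lambda_+\ge\max\{1,|\xi|\}$. Integrating the equation, and testing it with $k_\nu$, gives the last two of the relations
\begin{equation}\label{eq:kbounds}
 \begin{gathered}
 \|k_\nu\|_{L^\infty}=\varkappa^{-1},\qquad \|k_\nu'\|_{L^1}=2\varkappa^{-1},\qquad \nu\xi^2\|k_\nu\|_{L^1}=1,\\
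 \nu\|k_\nu'\|_{L^2}^2+\nu\xi^2\|k_\nu\|_{L^2}^2=\varkappa^{-1}.
 \end{gathered}
\end{equation}
In particular, $\nu|\xi|\|k_\nu'\|_{L^1}\le1$. By the equation, $\nu k_\nu''$ is a measure of total variation at most $4$.

Let $\mathsf e(x)=\frac12|\xi|e^{-|\xi||x|}$. At frequency $\xi$, the projection $I-\nabla\Delta^{-1}\dv$ is convolution in $x$ with the matrix $\Pi$ whose entries are
\[
 \Pi_{11}=\mathsf e,\qquad \Pi_{12}=\Pi_{21}=-\ii\sgn(\xi x)\,\mathsf e,\qquad \Pi_{22}=\delta_0-\mathsf e.
\]
These measures have bounded total variation. Set $\widehat{\nabla p}=\widehat G-\Pi*\widehat G$ and $l_\nu=k_\nu*\Pi$. Young's inequality gives $[\cO_\nu G]\le Cn_G$ and $|l_\nu|\le C$.

For $x<0$, split the integral $\int k_\nu(x-x')\mathsf e(x')\dd x'$ at $x'=x/2$. On $\{x'<x/2\}$, the mass of $\mathsf e$ is at most $e^{-|\xi||x|/2}$. On $\{x'>x/2\}$, we have $k_\nu(x-x')\le e^{-|\xi||x|/2}$. This proves the decay of $l_\nu$. Finally, $k_\nu\to\one_{\{x>0\}}$ boundedly as $\nu\to0$. Hence $(l_\nu)_{11}\to\int_{-\infty}^x\mathsf e$, which is \eqref{eq:l0}.
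\end{proof}

\subsection{The Wiener algebra}
For $v\in H^1(\R)$ and $r>0$, Cauchy--Schwarz on $\{|\xi|<r\}$ and on its complement gives $\|v\|_A\le C(r^{1/2}\|v\|_{L^2}+r^{-1/2}\|v'\|_{L^2})$. Optimizing in $r$ yields the classical inequality
\begin{equation}\label{eq:carlson}
 \|v\|_{L^\infty}\le\|v\|_A\le C\|v\|_{L^2}^{1/2}\|v'\|_{L^2}^{1/2}.
\end{equation}
If $G$ is supported in $\Omega$, then Fubini's theorem, Plancherel's theorem and \eqref{eq:carlson} give
\begin{equation}\label{eq:Ybounds}
 \begin{gathered}
 \|n_G\|_{L^1}=\int\|G(x,\cdot)\|_A\dd x,\qquad \|n_G\|_{L^2}\le C\|G\|_{L^2},\\
 \|G\|_{\cY}\le C\|G\|_{L^2}^{1/2}\|G\|_{H^1}^{1/2}.
 \end{gathered}
\end{equation}

\end{document}
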